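\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CP}{{\mathbb CP}}
\newcommand{\p}{{\partial}}
\newcommand{\Symp}{{\rm Symp}}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\Int}{{\rm Int}\,}
\newcommand{\al}{{\alpha}}
\newcommand{\be}{{\beta}}
\newcommand{\ga}{{\gamma}}
\newcommand{\de}{{\delta}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\io}{{\iota}}
\newcommand{\ka}{{\kappa}}
\newcommand{\la}{{\lambda}}
\newcommand{\si}{{\sigma}}
\newcommand{\om}{{\omega}}
\newcommand{\Ga}{{\Gamma}}
\newcommand{\De}{{\Delta}}
\newcommand{\La}{{\Lambda}}
\newcommand{\Si}{{\Sigma}}
\newcommand{\hV}{{\widehat V}}
\newcommand{\MS}{{\medskip}}
\newcommand{\NI}{{\noindent}}
\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\QED}{\hfill {\bf QED} \medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
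\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{$C^0$ rigidity of the Hamiltonian groups of simply connected
symplectic $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a closed simply connected $4$-manifold, and $\om$ a symplectic
form on $M$ whose cohomology class is rational. This paper shows that every
symplectomorphism of $(M,\om)$ that is sufficiently $C^0$-close to the
identity is Hamiltonian. It follows that a smooth uniform limit of
Hamiltonian diffeomorphisms is Hamiltonian, and that the symplectic mapping
class of a symplectic homeomorphism is well defined. No knowledge of the
mapping class group is needed, so the result applies to K3 surfaces and to
surfaces of general type as well as to rational surfaces. The proof uses the
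$J$-holomorphic rulings of two auxiliary ruled surfaces, one attached to a
Donaldson divisor and the other to an immersed symplectic torus, together
with the dilations of the Heisenberg group.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $(M,\om)$ be a closed symplectic manifold with symplectomorphism group
$\Symp(M)$ and Hamiltonian subgroup $\Ham(M)$. Fix a Riemannian metric, and
for a map $\phi$ from a subset of $M$ into $M$ put
$$
\|\phi\|=\sup_x\, {\rm dist}(x,\phi(x)).
$$
By the theorem of Eliashberg and Gromov, $\Symp(M)$ is closed in the
diffeomorphism group for the resulting $C^0$ topology. Whether $\Ham(M)$ is
$C^0$-closed in $\Symp(M)$ is a long-standing question with two halves. One
is the $C^0$ flux conjecture, which says that $\Ham(M)$ is closed in the
identity component $\Symp_0(M)$: see~\cite{LMP,Bu}. The other asks whether
$\Symp_0(M)$ is closed in $\Symp(M)$. When $M$ is simply connected
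$\Ham(M)=\Symp_0(M)$, and only the second half remains.

This second question cannot be answered by topology alone. As Seidel
discovered~\cite{Se}, the square of a Dehn twist in a $4$-manifold is
smoothly isotopic to the identity but very often is not symplectically so.
Using barcodes, Jannaud~\cite{J} showed that in certain Liouville domains
such maps stay away from the identity component in the $C^0$ sense. The
first nontrivial closed examples are due to Atallah--Mak--Wu~\cite{AMW}. They
proved that $\Ham(M)$ is a $C^0$-component of $\Symp(M)$ for rational
surfaces with $c_1\cdot[\om]>0$, with a few exceptions. Their argument rests
on the calculation of the symplectic mapping class group by
Li--Li--Wu~\cite{LLW}, which leaves out the forms of type ${\mathbb E}$, such
as the monotone cubic surface. Our main result needs no such calculation.

\begin{theorem}\label{thm:main}
Let $(M,\om)$ be a closed simply connected symplectic $4$-manifold such that
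$[\om]$ is a multiple of a rational class. Then there is $\de>0$ such that
every $\phi\in\Symp(M)$ with $\|\phi\|<\de$ is Hamiltonian. In particular,
$\Ham(M)$ is open and closed in $\Symp(M)$ for the $C^0$ topology.
\end{theorem}

This covers every simply connected projective surface with a Hodge form. It
also covers every rational surface with a rational class, whatever the sign
of $c_1\cdot[\om]$. To our knowledge, no closed simply connected case other
than a rational surface was known before. On the other hand, we say nothing
about irrational classes, which are allowed in~\cite{AMW}.

Write $\overline{\Symp}(M)$ and $\overline{\Ham}(M)$ for the closures of our
two groups in the homeomorphism group of $M$. Their elements are called
symplectic and Hamiltonian homeomorphisms. By $\pi_0\Symp(M)$ we always mean
the usual group of smooth symplectic isotopy classes.

\begin{cor}\label{cor:homeo}
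For $M$ as above, the projection $\Symp(M)\to\pi_0\Symp(M)$ extends to a
locally constant homomorphism on $\overline{\Symp}(M)$ and induces an
isomorphism
$$
\overline{\Symp}(M)\,/\,\overline{\Ham}(M)\;\cong\;\pi_0\Symp(M).
$$
Thus two symplectomorphisms that are isotopic through symplectic
homeomorphisms are symplectically isotopic.
\end{cor}

\begin{cor}\label{cor:twist}
Let $M$ be a smooth complete intersection surface other than $\CP^2$ and
$\CP^1\times\CP^1$, with the Fubini--Study form. Then $M$ has a
symplectomorphism that is smoothly isotopic to the identity, but is not a
uniform limit of Hamiltonian diffeomorphisms and is not isotopic to the
identity through symplectic homeomorphisms.
\end{cor}

The main tool is an idea of Gromov~\cite{G1}, in the form given to it by
Abreu--McDuff~\cite{AM}. The tame almost complex structures on a ruled
surface form a contractible space, and each of them determines a fibration
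by holomorphic spheres. Adding a large multiple of an area form on the base
then reduces questions about symplectomorphisms to questions about fiberwise
diffeomorphisms: see~\cite[\S4]{AM}. In general something is lost in this
passage to the limit, and the loss is measured by the strata of almost
complex structures that have negative sections. In \S\ref{sec:ruled} we keep
one or two sections holomorphic throughout. The passage to the limit can
then be undone by rescaling the fibers.

Of course $M$ itself is usually not ruled. But by work of Donaldson, Biran
and Giroux it is the union of an isotropic skeleton $L$ and a disc bundle,
and the ruled surface argument shows that the compactly supported
symplectomorphisms of a disc bundle form a connected group. Hence it is
enough to make $\phi$ the identity near $L$. (This way of studying
$\Symp(M)$ is due to Coffey~\cite{Co}.) Now $L$ is a graph with Lagrangian
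discs attached, and a theorem of Eliashberg--Polterovich unknots each disc
once its boundary is standard. The difficulty lies at the graph. One can
easily straighten $\phi$ there, but an arbitrary isotopy that does so will
drag the discs along and tangle them with each other. What is needed is an
isotopy that stays $C^0$-small.

The familiar rescaling $x\mapsto\phi(tx)/t$, $t\to0$, destroys smallness.
The opposite rescaling improves it, but requires $\phi$ to be given on an
unbounded region. As in Kirby's torus trick~\cite{K}, we create such a region
by pulling $\phi$ back under an immersion and lifting to a covering space.
In place of Kirby's torus we use the boundary of a neighborhood of an
immersed symplectic torus in $M$. This is a nilmanifold, and the dilations
of its universal cover improve smallness in three of the four directions.
The fourth direction is again controlled by a ruled surface. This is
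explained in \S\ref{sec:ball}, and the skeleton is dealt with in
\S\ref{sec:skel}.

\tableofcontents

\section{Disc bundles and ruled surfaces}\label{sec:ruled}

This section contains all our arguments with $J$-holomorphic curves. The two
results that are used later are Propositions~\ref{prop:conn}
and~\ref{prop:ext}.

\subsection{The rulings of $P_b$}

Let $\Si$ be a closed connected surface of positive genus with area form
$\si$. Let $\pi:Y\to\Si$ be a principal $\R/\Z$-bundle with a connection
form $\al$ such that $d\al=-\mu\,\pi^*\si$, where $\mu$ is a constant. If
$s$ denotes the second coordinate on $Y\times\R$, the form
\begin{equation}\label{eq:om}
\om=\pi^*\si+d(s\al)=(1-\mu s)\,\pi^*\si+ds\wedge\al
\end{equation}
is symplectic wherever $\mu s<1$, and only such values of $s$ will occur.
The generator $\p_z$ of the circle action satisfies $\om(\p_z,\cdot)=-ds$.

Collapsing the circles in $Y\times\{0\}$ turns $Y\times[0,b]$ into a
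symplectic disc bundle $E_b$ with zero section $\Si_0$. Every closed
symplectic surface of positive genus in a symplectic $4$-manifold has a
neighborhood of this kind. Collapsing also the circles in $Y\times\{b\}$
gives a ruled surface $P_b$ with a second section $\Si_\infty$. All
projections to $\Si$ are denoted by $\pi$, and $F$ is the class of the fiber
of $P_b$. We will use the following standard fact: see~\cite{M1,LM}.

\begin{prop}\label{prop:ruling}
Let $J$ be tamed by a symplectic form on $P_b$ that is deformation
equivalent to $\om$. Then the $J$-holomorphic spheres in class $F$ are
embedded, and are the fibers of a smooth fibration of $P_b$ that depends
smoothly on $J$. An embedded $J$-holomorphic surface $S$ with $S\cdot F=1$
meets each fiber once, transversally.
\end{prop}

No genericity is needed here. Since $\Si$ has positive genus, $F$ generates
$\pi_2(P_b)$, and so these spheres cannot degenerate. The next lemma lets us
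make the fibers standard near a section.

\begin{lemma}\label{le:straight}
Let $S$ be a symplectic section of a ruled surface $P$, and let $p$ be the
projection of a tubular neighborhood of $S$ whose fibers are symplectically
orthogonal to $S$. Let $q:P\to S$ be a fibration with $q|_S={\rm id}$ whose
fibers are symplectic and meet $S$ positively. Then $q$ may be altered in an
arbitrarily small neighborhood of $S$, keeping its fibers symplectic, so
that it equals $p$ near $S$. This can be done in compact smooth families,
and leaves $q$ unchanged if $q=p$ on that neighborhood.
\end{lemma}

\proof Along $S$ we have $dq=dp+A$, where $A$ maps the symplectic normal
bundle $\nu$ to $TS$. The kernel of $dp+tA$ is a graph over $\nu$, on which
the symplectic form is $1+t^2\det A$ times the area form of $\nu$. This
factor is positive at $t=1$, and hence for all $t\in[0,1]$.

Let $r$ be the distance from $S$. Given $r_0,\eta>0$, choose a function
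$\be(r)$ with values in $[0,1]$ that vanishes near $0$, equals $1$ for
$r\ge r_0$, and satisfies $|r\be'|\le\eta$. Let $q'(x)$ be the point at the
fraction $\be(r(x))$ of the way along the short geodesic from $p(x)$ to
$q(x)$. Since the distance between these points is $O(r)$, we have
$$
dq'=dp+\be A+O(r_0+\eta)\qquad\mbox{when } r\le r_0.
$$
Therefore, for small $r_0$ and $\eta$, $q'$ is a fibration with symplectic
fibers. It is joined to $q$ through fibrations by deforming $\be$ linearly
to $1$. \QED

\subsection{Forms that are positive on the fibers}

Let $X$ be either $\Int E_b$ or $Y\times(a,b)$, and write $\Symp_c(X)$ for
its group of compactly supported symplectomorphisms.

\begin{prop}\label{prop:deflate}
Let $\om_u=\om+d\be_u$, $u\in[0,1]$, be a smooth family of symplectic forms
on $X$, where the $\be_u$ are supported in a fixed compact set. Suppose that
each $\om_u$ is positive on the fibers of $\pi$. Then there is a smooth
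family of compactly supported diffeomorphisms $m_u$ with $m_u^*\om_u=\om$.
If $\om_u=\om$ for some $u$, then $m_u$ lies in the identity component of
$\Symp_c(X)$.
\end{prop}

\proof When $X=Y\times(a,b)$ we translate $s$ and multiply $\si$ by a
constant so that $a<0<b$. In both cases let $\ka_t$, $t\ge0$, be the map
that multiplies $s$ by $1+t$. On the disc bundle this is fiberwise
multiplication by $\sqrt{1+t}$. Then $\ka_t^{-1}(X)\subset X$, and
by~(\ref{eq:om})
$$
\ka_t^*(\om+t\,\pi^*\si)=(1+t)\,\om.
$$
The form $\om_u+t\pi^*\si$ is symplectic, since its square is
$\om_u^2+2t\,\om_u\wedge\pi^*\si>0$. Extend $\ka_t^*\be_u$ by zero to $X$,
and put
$$
\om_{u,t}=\om+\frac1{1+t}\,d(\ka_t^*\be_u).
$$
This equals $(1+t)^{-1}\ka_t^*(\om_u+t\pi^*\si)$ on $\ka_t^{-1}(X)$ and
equals $\om$ elsewhere. Hence it is symplectic.

The forms $(1-\tau)\om_u+\tau\om$, $\tau\in[0,1]$, are positive on the
fibers. By compactness they all become symplectic when $T\pi^*\si$ is added,
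for $T$ large. Pulling back by $\ka_T$, we see that the segment from
$\om_{u,T}$ to $\om$ consists of symplectic forms. We have therefore joined
$\om_u$ to $\om$ by a path of symplectic forms that differ from $\om$ by
differentials of compactly supported forms. Moser's argument along this path
gives $m_u$. If $\om_u=\om$ the path is constant, and so the Moser isotopy
is symplectic. \QED

\begin{prop}\label{prop:conn}
The group $\Symp_c(\Int E_b)$ is connected.
\end{prop}

\proof An element $\psi$ of this group extends to $P_b$. Let $J_0$ be a tame
almost complex structure for which $\Si_\infty$ and the fibers of $\pi$ are
holomorphic. Join $J_0$ to $\psi_*J_0$ by a path of tame structures $J_u$
that equal $J_0$ near $\Si_\infty$. Sending each $J_u$-holomorphic fiber to
its intersection with $\Si_\infty\cong\Si$ gives a path of fibrations
$\pi_u:P_b\to\Si$ from $\pi$ to $\pi\circ\psi^{-1}$. By
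Lemma~\ref{le:straight} we may suppose that $\pi_u=\pi$ near $\Si_\infty$.
Hence there is an isotopy $\chi_u$, starting at the identity and supported
away from $\Si_\infty$, such that $\pi_u\circ\chi_u=\pi$.

The map $\psi^{-1}\chi_1$ preserves each fiber of $\pi$. Since the compactly
supported diffeomorphisms of a disc form a contractible group~\cite{Sm}, it
is isotopic to the identity through compactly supported maps with the same
property. Compose this second isotopy with $\psi$ and append it to the
first. The result is a compactly supported isotopy $\psi_u$ of $\Int E_b$,
from the identity to $\psi$, that takes the fibers of $\pi$ to symplectic
surfaces at all times. Apply Proposition~\ref{prop:deflate} to
$\om_u=\psi_u^*\om$. Then $\psi_um_u$ is a path in $\Symp_c(\Int E_b)$ from
$m_0$ to $\psi m_1$, and both $m_0$ and $m_1$ lie in the identity component.
\QED

\subsection{Extending an embedding of $E_a$}

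We now take $\Si$ to be the torus $T^2$. The aim is to cut off an embedding
of $E_a$ in an arbitrarily thin layer. The corresponding statement for balls
is due to McDuff~\cite{M2}. We begin with a topological remark.

\begin{lemma}\label{le:equiv}
An $S^1$-equivariant diffeomorphism $\vartheta$ of $Y$ that is homotopic to
the identity is isotopic to the identity through equivariant
diffeomorphisms.
\end{lemma}

\proof The induced diffeomorphism of $T^2$ is isotopic to the identity.
After lifting this isotopy we may suppose that $\vartheta$ is a gauge
transformation $g:T^2\to S^1$. Let $m$ be the Euler number of $Y$ and
$\zeta\in\pi_1(Y)$ the class of the fiber. Then $\vartheta$ acts on
$\pi_1(Y)$ by $\ga\mapsto\ga\,\zeta^{[g](\ga)}$, where
$[g]\in H^1(T^2;\Z)$. This automorphism is inner, and so $[g]$ is divisible
by $m$ (and vanishes if $m=0$). But the horizontal lifts of the loops of
translations of $T^2$ end at gauge transformations whose classes fill out
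$mH^1(T^2;\Z)$. Composing with one of them makes $g$ null-homotopic. \QED

Given a closed $1$-form $\be$ on $T^2$, let $\theta_t$ be the flow of the
vector field $\xi$ with $\om(\xi,\cdot)=\pi^*\be$. This flow is symplectic
and equivariant. It preserves $s$, because $ds(\xi)=\pi^*\be(\p_z)=0$.

\begin{prop}\label{prop:ext}
Let $0<a<a'<b<c$, and let $f:E_{a'}\to E_c$ be a symplectic embedding that
is sufficiently $C^0$-close to the inclusion. Then there are a closed
$1$-form $\be$ on $T^2$ and a symplectomorphism $h$ of $E_c$ such that
$$
h=f\circ\theta_1\ \mbox{ on } E_a,\qquad h={\rm id}\ \mbox{ outside } E_b,
\qquad |s\circ h-s|\le2(b-a).
$$
\end{prop}

\proof We may suppose that $f(E_{a'})\subset\Int E_b$, that $f$ changes $s$
by less than $b-a$, and (by a degree argument) that $f(\Int E_a)$ contains
$\Si_0$. Let $X$ be the closure of $E_b-f(E_a)$. We will construct a
symplectomorphism $Y\times[a,b]\to X$ that is the identity near $s=b$ and
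equals $f\circ\theta_1$ near $s=a$. Its obvious extension to $E_c$ is the
required map $h$.
\MS

\NI{\it Step 1: fibering $X$.} For $\tau\in[0,a]$ choose a smooth family of
increasing diffeomorphisms $\varphi_\tau:[0,a']\to[\tau,a']$ with
$\varphi_0={\rm id}$, such that $\varphi_\tau(s)=s+\tau$ near $0$ and
$\varphi_\tau(s)=s$ near $a'$. Define $\om_\tau$ on $P_b$ to be
$$
f_*\bigl(\pi^*\si+d(\varphi_\tau(s)\al)\bigr)\quad\mbox{on } f(E_{a'})
$$
and to be $\om$ elsewhere. These forms are symplectic and $\om_0=\om$.
Further, $f\varphi_af^{-1}$ identifies
$(P_b-f(\Si_0)-\Si_\infty,\om_a)$ with $(\Int X,\om)$.

Apply Proposition~\ref{prop:ruling} to an $\om_a$-tame $J$ for which
$f(\Si_0)$ and $\Si_\infty$ are holomorphic. Then apply
Lemma~\ref{le:straight} near each of these two sections. We obtain a
fibration of $X$ over $T^2$ by symplectic annuli. Its fibers agree with
those of $\pi$ near $s=b$, and with their images under $f$ near the other
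boundary component.
\MS

\NI{\it Step 2: a diffeomorphism.} By~\cite{Sm}, the diffeomorphisms of an
annulus that are the identity near one boundary circle form a contractible
group. Hence there is a diffeomorphism $\chi:Y\times[a,b]\to X$ that is the
identity near $s=b$ and takes fibers to fibers. The orientation preserving
diffeomorphisms of a circle retract onto the rotations. So, after an isotopy
along the fibers, we may suppose that
$$
\chi(y,s)=f(\vartheta(y),s)
$$
on a collar of $s=a$, where $\vartheta$ is an equivariant diffeomorphism of
$Y$. Since $X$ misses $\Si_0$, we can compose $\chi$ with the projection
$E_b-\Si_0\to Y$. As $f$ is close to the inclusion, this shows that
$\vartheta$ is homotopic to the identity.

Observe that if a diffeomorphism is equivariant and preserves $s$, the
pullback of $\om$ still satisfies $\om(\p_z,\cdot)=-ds$, and so is positive
on the fibers. Therefore $\chi^*\om$ remains positive on the fibers if we
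precompose $\chi$ with such a diffeomorphism, provided that this is the
identity outside the collar. Doing so with the isotopy of
Lemma~\ref{le:equiv}, parametrized by $s$, we arrange that $\chi=f$ near
$s=a$.
\MS

\NI{\it Step 3: the cohomology class.} The form $\chi^*\om-\om$ now defines
an element of $H^2_c(Y\times(a,b);\R)\cong H^1(Y;\R)$. This element vanishes
on the circle fiber. Indeed, $\chi$ and $f$ together map a fiber of $E_b$ to
a disc with the same boundary, and this disc has area $b$ because
$\pi_2(E_b)=0$. Hence the class is represented by
$\rho(s)\,ds\wedge\pi^*\be$, where $\int\rho\,ds=1$ and $\be$ is a closed
$1$-form on $T^2$.

Let $\nu(s)$ equal $1$ near $a$ and vanish outside the region where
$\chi=f$. The map $\Theta(y,s)=\theta_{\nu(s)}(y,s)$ is equivariant,
preserves $s$, and satisfies
$$
\Theta^*\om=\om+\nu'(s)\,ds\wedge\pi^*\be.
$$
Since $\int\nu'\,ds=-1$, the form $(\chi\Theta)^*\om$ differs from $\om$ by
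the differential of a compactly supported form. It is also positive on the
fibers. Proposition~\ref{prop:deflate} therefore gives a diffeomorphism $m$,
equal to the identity near both ends, such that $\chi\Theta m$ is
symplectic. \QED

\section{A small isotopy on a ball}\label{sec:ball}

From now on $(M,\om)$ is as in Theorem~\ref{thm:main}. We will often pull
maps back by immersions. Let $e:N\to M$ be a symplectic immersion of a
$4$-manifold, and $Q\subset N$ a compact set. If $\phi$ is a symplectic
embedding defined near $e(Q)$ and $\|\phi\|$ is small, there is a unique map
$e^*\phi$ on a neighborhood of $Q$ that is close to the inclusion and
satisfies
$$
e\circ e^*\phi=\phi\circ e.
$$
It is a symplectic embedding, it depends smoothly on parameters, and
$\|e^*\phi\|\le C\|\phi\|$ for a constant $C$ that is independent of $\phi$.

\begin{prop}\label{prop:ball}
There is an open ball $U\subset M$ with the following property. For every
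$\eps>0$ there is $\de>0$ such that, if $\phi\in\Symp(M)$ and
$\|\phi\|<\de$, there is a smooth path of symplectic embeddings
$\io_t:U\to M$, $t\in[0,1]$, with
$$
\io_0=\phi|_U,\qquad \io_1={\rm id}|_U,\qquad \|\io_t\|<\eps.
$$
\end{prop}

\subsection{The Heisenberg cover}

Since $M$ is simply connected, some sphere in $M$ has positive area.
Composing it with a degree one map $T^2\to S^2$ gives a map $T^2\to M$ of
positive area. The pullback of $TM$ has a nowhere zero section, and so this
map is covered by a symplectic bundle monomorphism $TT^2\to TM$. Gromov's
$h$-principle for symplectic immersions~\cite[\S3.4.2]{G2} says that, when
the codimension is at least $2$, a map with such a lift that pulls back the
correct cohomology class is homotopic to a symplectic immersion. Thus $M$
contains an immersed symplectic torus, and there is a symplectic immersion
$$
e:E_c\to M
$$
of one of the disc bundles of \S\ref{sec:ruled}, with $\Si=T^2$.

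We may take $\si=dx\wedge dy$ to be translation invariant. The universal
cover of $Y$ is then $\R^3$ with $\al=dz-\mu x\,dy$, and the deck
transformations are left multiplications in the group
$$
H=\R^3,\qquad (x,y,z)\cdot(x',y',z')=(x+x',\,y+y',\,z+z'+\mu xy').
$$
This is the Heisenberg group, unless $\mu=0$ when it is abelian. The
universal cover of $E_c-\Si_0$ is $H\times(0,c]$, with the form
$dx\wedge dy+d(s\al)$. All left multiplications preserve this form. The
automorphism
$$
D_\la(x,y,z)=(\la x,\la y,\la^2z)
$$
of $H$, acting trivially on $s$, multiplies it by $\la^2$. Hence if $g$ is a
symplectic embedding of some region $H\times I$, then so is
$$
g^\la=D_\la^{-1}\circ g\circ D_\la.
$$
If we write $g(p,s)=(p\cdot v(p,s),\,s'(p,s))$ with $v(p,s)\in H$, then
\begin{equation}\label{eq:zoom}
g^\la(p,s)=\bigl(p\cdot D_\la^{-1}v(D_\la p,s),\ s'(D_\la p,s)\bigr).
\end{equation}
Suppose that $I$ is compact and that $g$ commutes with the deck
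transformations. Then $v$ is invariant under them, and so is bounded. We
draw two conclusions from~(\ref{eq:zoom}).

\begin{itemize}
\item[(a)] If $g$ is the lift close to the identity of a $C^0$-small map,
then $g^\la$ is small on any given compact set, uniformly for $\la\ge1$.
\item[(b)] In any case the $H$-component of $g^\la(p,s)$ tends to $p$ as
$\la\to\infty$, uniformly on compact sets, while the bound on $|s'-s|$ is
unchanged.
\end{itemize}

\NI Statement (b) also holds when $g$ is composed with a left
multiplication, and is uniform over compact families.

\subsection{Proof of Proposition~\ref{prop:ball}}

Fix levels $0<s_0<a<s_1<c$. Choose a small ball $U'$ in $H\times(s_0,a)$
that is mapped injectively into $M$. If it is small enough, there is a
compactly supported Hamiltonian isotopy $w_t$ of $H\times(s_0,c)$ with
$$
w_0={\rm id},\qquad w_1(U')\subset\{s>s_1\}.
$$
Let $U$ be a smaller ball with closure in $U'$, identified with its image in
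$M$.

Given $\eps$, choose $b\in(a,s_1)$ very close to $a$, and then
$a'\in(a,b)$. If $\de$ is small enough, Proposition~\ref{prop:ext} applies
to $f=e^*\phi$ and yields $\theta_t$ and $h$. Over the region $s\ge s_0$
these maps avoid $\Si_0$. Let $\tilde f$ be the lift of $f$ that is close to
the identity, $\tilde\theta_t$ the lifted flow, and $\tilde h$ the lift of
$h$ that is the identity for $s\ge b$. All three commute with the deck
transformations, and
$$
\tilde h=\ga\circ\tilde f\circ\tilde\theta_1\qquad\mbox{on }H\times[s_0,a]
$$
for some deck transformation $\ga$. Choose a path $\ga_t$ in $H$ from the
identity to $\ga$. For a large number $\La$, concatenate the following paths
of symplectic embeddings of $U$:
\begin{itemize}
\item[(i)] $\tilde f^\la$, for $1\le\la\le\La$;
\item[(ii)] $(\tilde f\,\tilde\theta_t)^\La$ followed by
$(\ga_t\,\tilde f\,\tilde\theta_1)^\La$, for $0\le t\le1$;
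\item[(iii)] $w_t^{-1}\circ\tilde h^\La\circ w_t$, for $0\le t\le1$.
\end{itemize}
The first path starts at $\phi|_U$. The last ends at the inclusion, because
$\tilde h^\La$ is the identity on $\{s>s_1\}$.

By (a), the maps in (i) move points by $O(\de)$, whatever $\La$ is. The maps
in (ii) change $s$ by $O(\de)$, and $\tilde h^\La$ changes $s$ by at most
$2(b-a)$. Therefore, by (b), once $\La$ is large the maps in (ii) and (iii)
move the points of $U$ by at most $C(\de+b-a)$. Here $\La$ depends on
$\phi$, but $C$ depends only on $e$ and $w_t$. Thus if $b-a$ and then $\de$
are chosen small enough, all these maps take $U$ into $U'$ and are
$\eps$-small when considered as maps into $M$. Reparametrize the path to
make it smooth. \QED

\section{Straightening along the skeleton}\label{sec:skel}

The goal of this section is the following result. The skeleton $L$ is chosen
in \S\ref{ss:skel}.

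\begin{prop}\label{prop:skel}
If $\phi\in\Symp(M)$ and $\|\phi\|$ is sufficiently small, there is
$k\in\Ham(M)$ such that $k\circ\phi$ is the identity near $L$.
\end{prop}

\subsection{The skeleton and its position in $M$}\label{ss:skel}

We use the following decomposition. The surface is constructed by
Donaldson~\cite{D} and the Weinstein structure on its complement by
Giroux~\cite{Gi}. The description near the surface is as in
Biran~\cite{Bi}.

\begin{theorem}\label{thm:DG}
After $\om$ is multiplied by a suitable positive constant, there are a
connected symplectic surface $\Si\subset M$ of positive genus that is
Poincar\'e dual to $[\om]$, and a primitive $\la$ of $\om$ on $W=M-\Si$,
with the following properties.
\begin{itemize}
\item[{\rm (i)}] $\Si$ has a neighborhood $E_b$, with $\mu=1$, on which
$\la=(s-1)\al$.
\item[{\rm (ii)}] The Liouville vector field $Z$ of $\la$ is gradient-like
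for an exhausting Morse function on $W$ with finitely many critical points.
\end{itemize}
\end{theorem}

(The genus is positive by the adjunction formula, since the degree of $\Si$
may be taken as large as we please.) The stable manifolds of the zeros of
$Z$ are isotropic, so the zeros have index at most $2$. The union of these
stable manifolds is a compact set $L$, the {\it skeleton}. Near $\Si$ we
have $Z=(s-1)\p_s$, and so the flow $Z_t$ of $Z$ gives a symplectomorphism
\begin{equation}\label{eq:E}
M-L\;\cong\;\Int E_1.
\end{equation}
Because $M$ is simply connected and $[\Si]\ne0$, the exact sequence of the
pair $(M,W)$ shows that $H^1(W;\R)=0$. Flowing a large sublevel set
backwards, we see that $L$ has arbitrarily small neighborhoods with no first
real cohomology.

After adding a small generic exact form to $\la$, we may suppose that the
trajectories between zeros always go from lower to strictly higher index.
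The Morse function can then be rearranged so that the zeros of index $2$ lie
above all the others: see~\cite[Ch.~10, 12]{CE}. Let $\Ga$ be the graph
formed by the stable manifolds of the zeros of index $0$ and $1$, and let
$U$ be the ball of Proposition~\ref{prop:ball}.

\begin{lemma}\label{le:graph}
There is a Hamiltonian diffeomorphism of $M$ that takes $\Ga$ into $U$.
\end{lemma}

\proof First move the zeros of index $0$ into $U$, and surround them by
small closed balls in $U$ whose boundaries are transverse to $Z$. What
remains of $\Ga$ is a finite set of disjoint arcs with ends on these balls.
Since $M$ is simply connected and has dimension $4$, a smooth isotopy that
is stationary near their ends carries these arcs into $U$ while avoiding the
balls. An isotopy of arcs with stationary ends is induced by a Hamiltonian
isotopy supported away from the balls, provided that at each instant the
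total area swept out by each arc is zero.

To arrange this, pick a short stationary segment on each arc. Take a Darboux
chart in $U$, which meets no other part of any arc at any time, in which the
segment is $\{(x,0,0,0)\}$. Replace the segment by
$$
x\mapsto(x,\,0,\,\rho(x)\cos Nx,\,\tau\rho(x)\sin Nx),
$$
where $\rho$ is a small bump function. When $\tau=0$ this can be done
without sweeping out any area. Varying $\tau$ in $[-1,1]$ then sweeps out an
area that is linear in $\tau$, with a coefficient that tends to infinity
with $N$. So for large $N$ we can choose $\tau=\tau(t)$ to cancel the area
swept out by the rest of the arc. \QED

We replace $\Si$ and $\la$ by their images, so that $\Ga\subset U$. Take a
sublevel set that contains exactly the zeros of index $0$ and $1$, and flow
it backwards. This gives a compact domain $K$, with $Z$ pointing outwards
along $\p K$, such that $Z_6(K)\subset U$. The part of $L$ that lies outside
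$\Int K$ is a union of disjoint closed Lagrangian discs $\De_1,\dots,\De_n$
with Legendrian boundaries in $\p K$.

Let $u$ be the time taken to flow from $\p K$, and let $\theta$ be a
coordinate on $\p\De_i$. Then $(\theta,u)\in S^1\times[0,\infty)$ are
coordinates on $\De_i$ away from its center. We write
$$
D_i(c)\subset\De_i
$$
for the open disc formed by the center and the points with $u>c$.

Apply the Legendrian neighborhood theorem in $\p K$ and transport the result
by the flow. This identifies a neighborhood of the collar $\{0\le u\le6\}$
of $\De_i$ with a neighborhood of the zero section in its cotangent bundle,
in such a way that
$$
Z=\p_u+p_\theta\,\p_{p_\theta}+p_u\,\p_{p_u}.
$$
By the Lagrangian neighborhood theorem this identification extends to a
neighborhood $\{|p|<\eta\}$ of all of $\De_i$. Here the norm is the
Euclidean one over the collar. We take $\eta$ so small that these
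neighborhoods are disjoint, that their parts over the collars lie in $U$,
and that their remaining parts miss $Z_5(K)$.

\subsection{Enlarging a neighborhood of $L$}

The isotopy that we construct will move the discs $\De_i$ very far in the
normal direction. In order to make room for it, let
$$
V=\Int Z_{1/2}(K)\;\cup\;\bigcup_i\,\{|p|<\eta\}\;\subset\;M,
$$
and let $\hV$ be the symplectic manifold obtained from $V$ by attaching the
whole of each cotangent bundle $T^*D_i(1)$. Two symplectic embeddings of
neighborhoods of $L$ into $\hV$ will be called {\it isotopic in $\hV$} if
their restrictions to some neighborhood of $L$ are joined by a smooth path
of symplectic embeddings into $\hV$.

\begin{lemma}\label{le:contract}
Suppose that $\phi\in\Symp(M)$ takes $L$ into $V$, and is isotopic in $\hV$
to the inclusion. Then there is $k\in\Ham(M)$ such that $k\circ\phi$ is the
identity near $L$.
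\end{lemma}

\proof Let $\be(u)$ be a nonincreasing function that equals $1$ for
$u\le1/2$ and $0$ for $u\ge1$. Define a vector field $Z'$ on $\hV$ to be $Z$
on $\Int Z_{1/2}(K)$, to be
$$
\be(u)\,\p_u+p_\theta\,\p_{p_\theta}+(1-\be'(u))\,p_u\,\p_{p_u}
$$
over $0\le u\le1$, and to be the radial field $p\,\p_p$ on $T^*D_i(1)$. Over
$\De_i$ it is the sum of the radial field and the cotangent lift of
$\be\p_u$. Hence it is a Liouville field.

Its backward flow $c_r$, $r\ge0$, decreases $|p|$ at least at the rate
$e^{-r}$. Therefore $c_r$ is a conformally symplectic embedding of $\hV$
into itself, with $c_r(V)\subset V$ and $c_r(L)=L$, and any compact subset
of $\hV$ is taken into $V$ when $r$ is large.

Let $\Phi_t$ be an isotopy in $\hV$ from $\phi$ to the inclusion. For large
$R$, the path $c_r\phi\,c_r^{-1}$, $0\le r\le R$, followed by the path
$c_R\Phi_tc_R^{-1}$, consists of symplectic embeddings of a neighborhood of
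$L$ into $V\subset M$. It joins $\phi$ to the inclusion. We may take this
neighborhood to have no first real cohomology. Then the path is generated by
a Hamiltonian, and cutting this off gives $k$. \QED

\subsection{Cutting off the small isotopy}

The isotopy $\io_t$ of Proposition~\ref{prop:ball} straightens $\phi$ near
$K$, and must now be cut off along the collars of the $\De_i$. If one simply
cuts off its Hamiltonian, there is no bound on how far points travel. We get
round this by first making the collars long and periodic.

\begin{lemma}\label{le:cut}
There is $\eps>0$ with the following property. Suppose that $\|\phi\|<\eps$,
and that $\phi|_U$ is joined to the inclusion by symplectic embeddings
$\io_t$ with $\|\io_t\|<\eps$. Then $\phi$ is isotopic in $\hV$ to an
embedding $\Phi$ that is the identity near $L-\bigcup_iD_i(2)$ and takes
each $D_i(3/2)$ into $T^*D_i(3/2)$.
\end{lemma}

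\proof We describe the construction for one disc. It is carried out for all
of them at the same time.
\MS

\NI{\it Step 1: long collars.} Near the collar, $M$ is a product of the
$(\theta,p_\theta)$-cylinder and the $(u,p_u)$-plane. In this plane fix a
disc of radius less than $\min(\eta,1)/4$ about $(3,0)$, and a circle $C$ in
this disc that misses the $u$-axis. Push a finger of fixed width out of the
segment $[1,5]\times\{0\}$ and wind it round and round $C$, so that one of
its sides runs along $C$. This gives a smooth family of immersed curves of
unit speed
$$
\ga_\tau:[1,5+\ell]\to\R^2,\qquad \tau\ge0,\quad \ell=\ell(\tau),
$$
starting with the segment itself, such that:
\begin{itemize}
\item[(i)] $\ga_\tau(u)=(u,0)$ for $u\le5/2$, and $\ga_\tau(u)=(u-\ell,0)$
for $u\ge7/2+\ell$;
\item[(ii)] each derivative of $\ga_\tau$ is bounded independently of $\tau$;
\item[(iii)] for large $\tau$, $\ga_\tau$ runs along $C$ on an arbitrarily
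long interval.
\end{itemize}
Extend $\ga_\tau$ along its normal lines to an area preserving immersion of
a strip $|p_u|\le\eta_1$. By (ii) we can take $\eta_1$ to be independent of
$\tau$. The product with the identity of the cylinder is a symplectic
immersion
$$
e_\tau:N_\tau=\{|p_\theta|,|p_u|\le\eta_1\}\longrightarrow U,\qquad
N_\tau\subset T^*\bigl(S^1\times[1,5+\ell]\bigr).
$$
Again by (ii), we can choose $\eps$ independently of $\tau$ so that the
pullbacks $e_\tau^*\io_t$ are defined near the part
$\{3/2\le u\le9/2+\ell\}$ of the zero section, are embeddings there, and
move points by less than $\min(1,\eta_1)/8$.

Choose a smooth family of diffeomorphisms $[1,5+\ell]\to[1,5]$, starting
with the identity, that equal $u$ for $u\le9/4$ and $u-\ell$ for
$u\ge15/4+\ell$. Let $B_\tau$ be their cotangent lifts. These stretch the
fibers by an unbounded factor, which is the reason for introducing $\hV$.

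Suppose that $\Psi$ is a symplectic embedding into $N_\tau$, defined near
the same part of the zero section, that equals $e_\tau^*\io_t$ for
$u\le5/2$ and $e_\tau^*\phi$ for $u\ge7/2+\ell$. Suppose also that it takes
$\{2\le u\le4+\ell\}$ into $\{15/8\le u\le33/8+\ell\}$. Then we get a map
$\Phi(\Psi)$ from a neighborhood of $L$ into $\hV$ by using
$$
\io_t\ \mbox{ near }L-\textstyle\bigcup_iD_i(2),\qquad
B_\tau\Psi B_\tau^{-1}\ \mbox{ near }\{2\le u\le4\},\qquad
\phi\ \mbox{ near }D_i(4).
$$
By (i) these formulas match. We claim that, if $\eps$ is small enough,
$\Phi(\Psi)$ is injective on $L$, and so is an embedding near $L$. The
annulus $\{2\le u\le4\}$ is taken into the cotangent bundle of
$\{15/8\le u\le33/8\}$. All other points of $L$ are moved by less than
$\eps$, and so can only land there if they lie in the annulus
$\{3/2<u<9/2\}$ of the same disc. On this annulus the map is conjugate to
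$\Psi$, and so is injective. Finally, the inner and outer pieces are mapped
injectively, and their images are disjoint because $\eps$ is small.

In particular, taking $t=0$ and $\Psi=e_\tau^*\phi$, we find that $\phi$ is
isotopic in $\hV$ to $\Phi(e_\tau^*\phi)$ for every $\tau$.
\MS

\NI{\it Step 2: the cutoff.} Over the interval in (iii), $e_\tau$ is part of
the infinite cyclic covering
$$
\widetilde N=\{|p_\theta|,|p_u|\le\eta_1\}\subset T^*(S^1\times\R)
\longrightarrow N
$$
of a fixed compact neighborhood $N\subset U$ of the Lagrangian torus
$S^1\times C$. Since $U$ is a ball, the path $\io_t$ is generated by a
Hamiltonian. Cutting this off gives a Hamiltonian isotopy $k_t$, supported
in $\Int N$, such that $k_t\circ\phi=\io_t$ near the torus. Lift its
Hamiltonian to $\widetilde N$, and let $R\ge1$ be a bound for the
$u$-component of the resulting vector field. This bound depends on $\phi$,
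but not on $\tau$.

Now fix $\tau$ so large that $\ga_\tau$ runs along $C$ on an interval
$[u_0-6R,\,u_0+1]$. Multiply the lifted Hamiltonian by a function of $u$
with values in $[0,1]$ that equals $1$ for $u\le u_0$ and $0$ for
$u\ge u_0+1$. The $u$-component of its vector field is its derivative with
respect to $p_u$, and so is still bounded by $R$. Therefore its flow $k_t'$
changes $u$ by at most $R$, equals the lift of $k_t$ for $u\le u_0-R$, and
is the identity for $u\ge u_0+1$. Near the zero section define
$$
\Psi_t=\left\{\begin{array}{ll}
e_\tau^*\io_t&\mbox{for }u\le u_0-2R,\\[2pt]
k_t'\circ e_\tau^*\phi&\mbox{for }u\ge u_0-5R.
\end{array}\right.
$$
The two formulas agree on the overlap, and each defines an embedding. A
point at which only the first applies is taken into $\{u<u_0-4R\}$, and a
point at which only the second applies is taken into $\{u>u_0-4R\}$. Hence
$\Psi_t$ is an embedding. It satisfies the conditions of Step~1, and
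$\Psi_0=e_\tau^*\phi$.

Thus $\phi$ is isotopic in $\hV$ to $\Phi=\Phi(\Psi_1)$. Since $\io_1$ is
the inclusion, $\Phi$ has the required properties. \QED

\subsection{Unknotting the discs}

The last ingredient is the following theorem of
Eliashberg--Polterovich~\cite{EP}.

\begin{theorem}\label{thm:EP}
A properly embedded Lagrangian plane in $T^*\R^2$ that coincides with the
zero section outside a compact set can be taken to the zero section by a
compactly supported Hamiltonian isotopy.
\end{theorem}

\begin{lemma}\label{le:unknot}
An embedding $\Phi$ as in Lemma~\ref{le:cut} is isotopic in $\hV$ to the
inclusion.
\end{lemma}

\proof Put $D=D_i(3/2)$, and identify it with $\R^2$. Then $T^*D$ is an open
subset of $\hV$ that meets $\Phi(L)$ exactly in $\Phi(D)$, and
Theorem~\ref{thm:EP} applies to $\Phi(D)$. So we may suppose that
$\Phi(D)=D$, with $\Phi$ still equal to the identity near the part of $L$
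that lies outside compact subsets of these discs. By~\cite{Sm}, $\Phi|_D$ is
isotopic to the identity with compact support. After composing with the
cotangent lift of such an isotopy, we may suppose that $\Phi$ fixes $D$
pointwise.

Finally, let $m_\tau(q,p)=(q,\tau p)$. The embeddings
$m_\tau^{-1}\Phi\,m_\tau$, $0<\tau\le1$, are symplectic near $D$, and they
extend smoothly to $\tau=0$. The limit is the map induced by $d\Phi$ on the
normal bundle of $D$. This is the identity, because $\Phi$ is symplectic and
fixes $D$. \QED

\NI{\bf Proof of Proposition~\ref{prop:skel}}

Let $\eps$ be as in Lemma~\ref{le:cut}, and let $\de\le\eps$ be given by
Proposition~\ref{prop:ball}. If $\|\phi\|<\de$, Lemmas~\ref{le:cut}
and~\ref{le:unknot} show that $\phi$ is isotopic in $\hV$ to the inclusion.
Now use Lemma~\ref{le:contract}. \QED

\NI{\bf Proof of Theorem~\ref{thm:main}}

Let $k$ be as in Proposition~\ref{prop:skel}. By~(\ref{eq:E}), $k\circ\phi$
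has compact support in $\Int E_b\subset M$ for some $b<1$.
Proposition~\ref{prop:conn} shows that it lies in $\Symp_0(M)=\Ham(M)$, and
hence so does $\phi$. A subgroup that contains a neighborhood of the
identity is open and closed. \QED

\section{Symplectic homeomorphisms and Dehn twists}\label{sec:homeo}

It remains to deduce the two corollaries.
\MS

\NI{\bf Proof of Corollary~\ref{cor:homeo}}

The uniform distance between symplectomorphisms $\phi$ and $\psi$ is
$\|\phi\psi^{-1}\|$. So, by Theorem~\ref{thm:main}, all the
symplectomorphisms within distance $\de/2$ of a given element of
$\overline{\Symp}(M)$ have the same isotopy class. Assigning this class to
the element defines a locally constant extension of the projection. It is a
homomorphism because composition is continuous, and its kernel is the
closure of $\Ham(M)$. \QED

\NI{\bf Proof of Corollary~\ref{cor:twist}}

Such a surface is simply connected by the Lefschetz theorem, and its
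symplectic class is a multiple of an integral class. Seidel~\cite{Se} shows
that it carries a Dehn twist whose square is smoothly isotopic to the
identity but is nontrivial in $\pi_0\Symp(M)$. Now apply
Corollary~\ref{cor:homeo}. \QED

\begin{remark}\rm
The rationality of $[\om]$ is used only in Theorem~\ref{thm:DG}, and so
Proposition~\ref{prop:ball} holds for every closed symplectic $4$-manifold
that contains an immersed symplectic torus. Simple connectivity is used to
find this torus, to move the graph $\Ga$ into a ball, and to dispose of
flux. We do not know how to remove either hypothesis. Note also that the
Hamiltonian isotopy from the identity to $\phi$ that we construct need not
be $C^0$-small, since control is lost in Proposition~\ref{prop:conn} and in
Lemma~\ref{le:unknot}. Thus we have not shown that $\Ham(M)$ is locally path
connected in the $C^0$ topology.
\end{remark}

\end{document}
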